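\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[T1]{fontenc}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Qpb}{\overline{\Q}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Tor}{Tor}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\numberwithin{equation}{section}
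\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}

\title{Analytic ranks in $p$-power towers of modular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Brumer's conjecture predicts that the rank of the modular Jacobian $J_0(Q)$ is asymptotically half of its dimension, the least value compatible with the signs of the functional equations. We prove this along every tower $Q=Np^n$, with $N$ and $p$ fixed. More precisely, all but $O(p^{n/2})$ of the weight two newforms of level $Np^n$ have analytic rank zero or one. The proof interpolates central values and Heegner points over the same big Hecke algebra. Modular symbols, together with an induction on the tame level in which the prime $p$ changes, produce a form of rank zero on each component. Heegner points then carry the information to almost all weight two forms on that component, of either sign.
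\end{abstract}

\tableofcontents

\section{Introduction}

This paper brings together two subjects that are usually pursued separately: the statistics of orders of vanishing of modular $L$-functions, and the representation theory of completed cohomology. The link between them is that excess vanishing at the center is confined to a proper closed subset of the spectrum of a big Hecke algebra, and such a subset contains very few classical forms.

\subsection{Ranks of modular Jacobians}

For a newform $f$ with trivial character, let $r(f)$ be the order of vanishing of $L(f,s)$ at the center. The functional equation determines the parity of $r(f)$, and the minimalist conjecture asserts that $r(f)\le 1$ for almost all $f$. In weight two it goes together with Brumer's conjecture \cite{Br} that the rank of $J_0(Q)(\Q)$ is asymptotic to $\frac12\dim J_0(Q)$. We establish both in the depth aspect.

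Fix a prime $p$ and an integer $N\geq1$ prime to $p$. The number of weight two newforms on $\Gamma_0(Np^n)$ has order of magnitude $p^n$.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:intro1}
All but $O_{N,p}(p^{n/2})$ of the newforms $f$ of weight two on $\Gamma_0(Np^n)$ satisfy $r(f)\le1$.
\end{theorem}

Thus $L'(f,1)\neq0$ for $100\%$ of the odd forms, and $L(f,1)\ne0$ for $100\%$ of the even ones.

\begin{theorem}[Theorem \ref{thm:rank}]\label{thm:intro2}
As $n\to\infty$,
\begin{align*}
\rank J_0(Np^n)(\Q)&=\tfrac12\dim J_0(Np^n)+O_{N,p}(p^{n/2}),\\
\ord_{s=1}L(J_0(Np^n),s)&=\tfrac12\dim J_0(Np^n)+O_{N,p}(np^{n/2}).
\end{align*}
\end{theorem}

\begin{rmk}
There is no restriction on $N$, on $p$, or on residual Galois representations. The constants come from noetherian induction and we have no control over them. In particular, we say nothing about prime levels tending to infinity, the setting in which Brumer's conjecture is most often stated. We also obtain no archimedean lower bounds for the $L$-values.
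\end{rmk}

\subsection{Two interpolations}

All newforms of levels $Np^n$ define points of a big Hecke algebra $\T$. We study two objects over $\T$.

The first is a finitely generated module $\cP$ containing the modular symbols that compute central values. The $p$-adic Langlands correspondence bounds the generic rank of $\cP$ by four. Symbols twisted by odd quadratic characters account for two of these dimensions, and they vanish at even forms. If the untwisted symbol is generically nonzero, it accounts for the other two. It must then be nonzero at every even form in a dense open set (Proposition \ref{prop:propagate}).

To verify the hypothesis, we use forms of level $N$ and large weight. The same forms can be studied $\ell$-adically for a prime $\ell\mid N$, where their tame level is smaller. This gives an induction, which ends at level one and the prime $2$.

The second object is an element of $\T$ interpolating the $p$-adic logarithms of Heegner points (Proposition \ref{prop:element}). One weight two form with $r(f)=0$ suffices to make such an element nonzero on a component. Wherever it is nonzero in weight two, the Gross--Zagier formula gives $r(f)\le1$, whatever the sign of $f$.

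\subsection{Relation to previous work}

The strongest earlier results that we know in the level aspect come from mollified moments. At prime level, at least half of the even forms have rank zero \cite{IS}, at least $7/8$ of the odd forms have rank one, and the average analytic rank is less than $1.2$ \cite{KMV}. At level $p^n$, Balkanova and Frolenkov \cite{BF1}, improving on Rouymi \cite{Ro}, showed that at least a quarter of all central values are nonzero.

For forms of level one and growing weight, a positive proportion in each weight was obtained in \cite{BF2}. Very recently Xue \cite{Xue} obtained proportion one, also for each fixed quadratic twist, and Jin \cite{Jin} proved nonvanishing for every even form of level one. Both use congruences modulo $2$. Those results concern values rather than derivatives, and our intermediate Theorem \ref{thm:even} is weaker than Jin's at level one.

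Several ideas below are borrowed. Lemma \ref{lem:fu} is the $\SL_2$ case of a theorem of Fu \cite{Fu}, who builds on Ardakov--Wadsley \cite{AW}; we include a short proof valid for all $p$. The symbol $\{0,\infty\}$ is treated as an invariant functional on completed cohomology by Colmez--Wang \cite{CW}. The division of $\cP$ into two halves is an automorphic counterpart of the local sign decomposition of Burungale--Kobayashi--Nakamura--Ota \cite{BKNO}. The interpolation of logarithms of Heegner points follows Bertolini--Darmon--Prasanna \cite{BDP}, and Howard \cite{Ho} used Heegner points to propagate analytic rank one in Hida families. Reducing to level one through $p$-adic families for varying $p$ is a strategy of Newton--Thorne \cite{NT}.

\section{Preliminaries}

We fix an isomorphism $\C\simeq\Qpb$. Let $L\subset\Qpb$ be a finite extension of $\Q_p$, with integers $\cO$, uniformizer $\varpi$ and residue field $\F$. Set
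\[G=\PGL_2(\Q_p),\qquad K=\PGL_2(\Z_p),\qquad \tau=\mat p001,\qquad \Gamma=\mat{\Z_p^\times}001.\]
For even $k\ge2$, let $W_k$ be the space of homogeneous polynomials of degree $k-2$ in two variables, with the action $(gP)(v)=\det(g)^{k/2-1}P(g^{-1}v)$.

\subsection{Newforms and their twists}

A newform is always cuspidal and normalized, with trivial character. We write $\pi_f$ for its local component at $p$. The root number of a form of weight $k$ is $\epsilon(f)=(-1)^{k/2}\prod_\ell\epsilon_\ell(f)$, where the $\epsilon_\ell(f)$ are the Atkin--Lehner eigenvalues. We call $f$ even or odd according to this sign. If a quadratic character $\chi$ takes the value $1$ at each prime dividing the level, then $\epsilon(f\otimes\chi)=\chi(-1)\epsilon(f)$.

\begin{theorem}[\cite{BFH}]\label{thm:bfh}
Let $f$ be a newform and $S$ a finite set of primes containing those that divide its level. There are quadratic characters $\chi,\chi'$, equal to $1$ on $S$, such that $r(f\otimes\chi)=0$ and $r(f\otimes\chi')=1$. Necessarily $\chi(-1)=\epsilon(f)=-\chi'(-1)$.
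\end{theorem}

\subsection{Banach representations of $G$}

Let $\Pi$ be an admissible unitary $L$-Banach representation of $G$, and let $M$ be the $\cO$-dual of its unit ball. Then $M$ is finitely generated over $\Lambda=\cO[[K]]$. After enlarging $L$, it lies in a finite product $\mathfrak C$ of blocks of the category dual to locally finite smooth representations. This is an abelian category of compact $G$-modules. An absolutely irreducible Banach representation is \emph{ordinary} if it is a subquotient of the parabolic induction of a unitary character.

\begin{theorem}[Pa\v{s}k\=unas \cite{Pa}, Pa\v{s}k\=unas--Tung \cite{PT}]\label{thm:pt}
Let $Z$ be the center of $\mathfrak C$.
\begin{enumerate}
\item The ring $Z$ is a finite product of complete noetherian local $\cO$-algebras with finite residue fields. There is an exact, faithful, $Z$-linear functor $\fm$ from $\mathfrak C$ to $Z$-modules, and $\fm(M)$ is finitely generated.
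\item Let $L'/L$ be finite, and let $\Pi'\subset\Pi\otimes L'$ be a closed subrepresentation on which $Z$ acts by scalars. Then $\Pi'$ has finite length. If it has an absolutely irreducible non-ordinary subquotient $B$, then $\Pi'\simeq B^{\oplus d}$ for some $d$.
\end{enumerate}
\end{theorem}

Here $\fm=\Hom(P,-)$ for a projective generator $P$. Part (2) expresses two facts from \cite{PT}: the ring $Z[1/p]$ is the generic fiber of a product of pseudo-deformation rings, and the block of $B$ is anti-equivalent to finite length modules over the completion of $Z[1/p]$ at the corresponding point.

\begin{theorem}[Colmez \cite{Co}; see also \cite{CD,CDP}]\label{thm:colmez}\hfill
\begin{enumerate}
\item If $Y$ is an irreducible object of $\mathfrak C$, then $Y^{\tau=1}$ is finitely generated over $\F[[\Gamma]]$.
\item If $B$ is absolutely irreducible and non-ordinary, then the $\Gamma$-coinvariants of $(B^*)^{\tau=1}$ have dimension two.
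\end{enumerate}
\end{theorem}

Both follow from the description of the restriction to the Borel subgroup by $(\varphi,\Gamma)$-modules, and from the identification of $D^{\psi=1}$ with Iwasawa cohomology \cite{CC}. In (1), the module $Y^{\tau=1}$ maps with finite kernel to $D^{\psi=1}$, for an \'etale $(\varphi,\Gamma)$-module $D$ in characteristic $p$. In (2), one has $(B^*)^{\tau=1}\simeq H^1_{\rm Iw}(\Q_p,V)$ with $V$ absolutely irreducible of dimension two, and the coinvariants are $H^1(\Q_p,V)$.

\section{Multiplicities in Iwasawa modules}

For $m\ge2$, let $J_m$ be the principal congruence subgroup of level $p^m$ in $\SL_2(\Z_p)$. It is a uniform pro-$p$ group, and we identify it with its image, an open normal subgroup of $K$. The ring $\cO[[J_m]]$ is a noetherian domain. For a finitely generated $\Lambda$-module $X$, put
\[\rho(X)=\frac{\rank_{\cO[[J_m]]}X}{[K:J_m]}.\]
This is additive in $X$ and independent of $m$. We call $X$ torsion if $\rho(X)=0$.

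\subsection{Differential operators with varying weight}

\begin{lemma}[cf.\ \cite{Fu}]\label{lem:fu}
Let $a\in\cO[[J_m]]$ be nonzero. The dimension of the kernel of $a$ on $W_k$ is bounded independently of $k$.
\end{lemma}

\begin{proof}
Realize $\mathrm{Sym}^s$ as polynomials $P(x)$ of degree at most $s$, so that $W_k$ is the case $s=k-2$. By Taylor's formula, $g=\mat\alpha\beta\gamma\delta\in J_m$ acts by
\[(\beta x+\delta)^sP\Big(\frac{\alpha x+\gamma}{\beta x+\delta}\Big)=\sum_{j\ge0}(\beta x+\delta)^s\,\frac{u_g(x)^j}{j!}\,\partial^jP,\qquad u_g(x)=\frac{\alpha x+\gamma}{\beta x+\delta}-x.\]
Here $u_g\in p^2\Z_p\langle x\rangle$, and $(\beta x+\delta)^s$ lies in the Tate algebra $\Z_p\langle x,s\rangle$. Integrating against the measure $a$, we find that $a$ acts through an operator
\[a(s)=\sum_{i,j}a_{ij}(s)x^i\partial^j,\qquad a_{ij}\in\cO\langle s\rangle,\quad a_{ij}\to0.\]
The matrix coefficients of the $\mathrm{Sym}^s$ span a dense subspace of $C(J_m,L)$, so some $a_{ij}$ is nonzero. Let $b$ generate the ideal of the $a_{ij}$ in the principal ideal domain $L\langle s\rangle$, and write $a(s)=b(s)a'(s)$. We may discard the finitely many zeros of $b$.

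The operator $a'(s)$ is nonzero for every $s\in\Z_p$, and it is continuous in $s$ for the Gauss norm. Scale it to have norm one. The order $r$ in $\partial$ of its reduction modulo $\varpi$ is then a locally constant function of $s\in\Z_p$, hence bounded.

It remains to see that $a'(s)$ has at most $r$ independent polynomial solutions. Let $\mathcal E$ be the completion of $L(x)$ for the Gauss norm. The $\varpi$-adic completion of $\cO_{\mathcal E}[\partial]$ acts on $\mathcal E$, and its reduction $\F(x)[\partial]$ has Euclidean division. Successive approximation gives
\[\partial^r=v\,a'(s)+\sum_{j<r}c_j\partial^j,\]
with $v$ in this completion and $c_j\in\cO_{\mathcal E}$. So every solution satisfies one monic equation of order $r$. Any $r+1$ polynomial solutions therefore have zero Wronskian, and are linearly dependent.
\end{proof}

\subsection{The rank formula}

We write $C(K/J_m)$ for the regular representation over $\Qpb$.

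\begin{prop}\label{prop:rank}
Let $e$ be an endomorphism of a finitely generated $\Lambda$-module $X$. The rank of $e$ on $\Hom_\Lambda(X,W)$ is $\rho(eX)\dim W+E$, where:
\begin{enumerate}
\item $E=O(1)$ for $W=W_k\otimes\sigma$, with $\sigma$ a fixed finite-dimensional smooth representation;
\item $E=O(p^{2m})$ for $W$ any subrepresentation of $C(K/J_m)$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $h(X)=\dim\Hom_\Lambda(X,W)$. The rank in question is $h(X)-h(X/eX)$, so we may take $e=1$.

Suppose first that $X$ is torsion. Choose $m$ with $J_m$ trivial on $\sigma$. Then $X$ is a quotient of a finite sum of modules $\cO[[J_m]]/\cO[[J_m]]a$ with $a\ne0$, and (1) follows from Lemma \ref{lem:fu}. For (2) we have $h(X)\le\rank_\cO X_{J_m}$, which is $O(p^{2m})$ for a torsion module by Harris's theorem \cite{Ha}.

The group $K$ has no nontrivial finite normal subgroup, so $\F[[K]]$ is prime \cite{AB}, and hence so is $\Lambda$. Its Goldie quotient ring, obtained by inverting the nonzero elements of $\cO[[J_2]]$, is therefore simple artinian. For general $X$, it follows that there are integers with $b/a=\rho(X)$ and maps $\Lambda^b\to X^a$ and $X^a\to\Lambda^b$ with torsion cokernels. Apply the torsion case to these cokernels, and use $h(\Lambda)=\dim W$.
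\end{proof}

\begin{lemma}\label{lem:twelve}
If $p=2$, then $12\rho(X)$ is an integer.
\end{lemma}

\begin{proof}
The matrices $\mat abcd$ with $b,c$ even and $a\equiv d\pmod 4$ define a pro-$2$ subgroup $K'\subset K$ of index $12$ that contains $J_2$. Their traces are $2$ modulo $4$, while involutions in $\PGL_2$ have trace zero. So $K'$ is torsion-free, and the noetherian local ring $\cO[[K']]$ has finite global dimension \cite{Se}. Thus $X$ has a finite free resolution over it.
\end{proof}

\section{Completed modular symbols}

\subsection{Set-up}

Fix $N$ prime to $p$, and signs $\eta_\ell$ for the primes $\ell\mid N$. Let $\cS$ be the set of newforms of all weights and all levels $Np^n$, $n\ge0$, with $\epsilon_\ell(f)=\eta_\ell$ for $\ell\mid N$. There are finitely many choices of signs, so it is enough to treat one. The root number of a form of level $N$ in $\cS$ depends only on its weight $k$, and alternates with $k/2$.

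Let $K^p\subset\GL_2(\widehat\Z^p)$ be the subgroup of type $\Gamma_0(N)$, and let $\Delta_0$ be the group of degree zero divisors on $\mathbb P^1(\Q)$. Completed cohomology with compact supports \cite{Em} can be described by modular symbols \cite{AS,CW}. It is the space of functions
\[\Phi:\Delta_0\times\GL_2(\mathbb A_f)/K^p\longrightarrow L\]
that are additive in the first variable, continuous in the second, and invariant under the diagonal action of $\GL_2^+(\Q)$. It is an admissible unitary representation of $\GL_2(\Q_p)$ under right translation. It also carries commuting actions of the Hecke operators and of $\mathrm{Gal}(\overline\Q/\Q)$.

Let $\Pi$ be the closed subspace on which the center acts trivially and, for each $\ell\mid N$, the Atkin--Lehner operator acts by $\eta_\ell$ and the trace to tame level $N/\ell$ vanishes. Let $M$ and $Z$ be as in Theorem \ref{thm:pt}, and let $\T\subset\End_G(M)$ be the $Z$-algebra generated by the $T_\ell$ for $\ell\nmid Np$. It is commutative and embeds in $\End_Z\fm(M)$. Hence it is noetherian, compact and semilocal.

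For a subrepresentation $\sigma$ of $C(K/J_m)$, Frobenius reciprocity and the Eichler--Shimura isomorphism give
\begin{equation}\label{eq:classical}
\Hom_\Lambda(M,(W_k\otimes\sigma)^*)=\Hom_K(W_k\otimes\sigma,\Pi\otimes\Qpb)=\mathrm{Eis}\oplus\bigoplus_{f}H_f\otimes\Hom_K(\sigma,\pi_f).
\end{equation}
The sum is over $f\in\cS$ of weight $k$, and $H_f$ is an odd irreducible Galois representation of dimension two. The dimension of the boundary part $\mathrm{Eis}$ is at most the number of cusps, which is $O(p^{2m})$.

The summands are separated by the $T_\ell$, and $H_f\otimes\pi_f\otimes W_k$ is irreducible under $\mathrm{Gal}(\overline\Q/\Q)\times G$. So $\T$ acts on it by a character $\lambda_f$. We have $\lambda_f(T_\ell)=\ell^{1-k/2}a_\ell(f)$.

\subsection{Sparse sets and large primes}

For an ideal $I\subset\T$ and an element $t\in\T$, put
\[\cS(I,t)=\{f\in\cS:\lambda_f(I)=0,\ \lambda_f(t)\ne0\},\qquad\rho(I,t)=\rho\big(t(M/IM)\big).\]
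Replacing $M$ by $M/IM$ in \eqref{eq:classical} cuts out the subspace killed by $I$. Computing the rank of $t$ there with Proposition \ref{prop:rank}, we get
\begin{equation}\label{eq:count}
2\sum_{\substack{f\in\cS(I,t)\\ \text{of weight }k}}\dim\Hom_K(\sigma,\pi_f)=\rho(I,t)(k-1)\dim\sigma+E.
\end{equation}
Here $E=O(1)$ if $\sigma$ is fixed, and $E=O(p^{2m})$ if $k=2$ and $\sigma\subset C(K/J_m)$.

\begin{definition}
A subset of $\cS$ is \emph{sparse} if it contains $O(p^{n/2})$ forms of weight two and level $Np^n$, and if, for each fixed $n$, the number of its forms of level $Np^n$ and weight $k$ is bounded in $k$. A prime $\fq\subset\T$ is \emph{large} if $\rho(\fq,t)>0$ for all $t\notin\fq$.
\end{definition}

\begin{prop}\label{prop:supply}
If $\rho(I,t)=0$, then $\cS(I,t)$ is sparse. If $\rho(I,t)>0$, then $\cS(I,t)$ contains:
\begin{enumerate}
\item $\frac12\rho(I,t)k+O(1)$ forms of level $N$ and weight $k$;
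\item all but $O(1)$ forms of level one and weight $k$, if $(N,p)=(1,2)$;
\item an even form of weight two whose level is divisible by $p^2$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose $\rho(I,t)=0$. The bound at fixed level is \eqref{eq:count} for $\sigma=C(K/J_m)$ with a fixed $m\geq n$. Next let $f$ have weight two and level $Np^n$ with $n\ge3$, and take $m=\lceil n/2\rceil$. In the Kirillov model of $\pi_f$, the newvector $v$ is the characteristic function of $\Z_p^\times$. The vector $\tau^mv$ is fixed by $J_m$. Its translates by $\mat1{\Z_p}01$ span the functions on $p^{-m}\Z_p^\times$ that are invariant under translation by $\Z_p$. Hence $\dim\pi_f^{J_m}\ge p^m-p^{m-1}$. By \eqref{eq:count} for $\sigma=C(K/J_m)$, there are $O(p^m)$ such $f$ in $\cS(I,t)$.

Now suppose $\rho(I,t)>0$. Part (1) is \eqref{eq:count} for trivial $\sigma$.

For (2), let $c$ be complex conjugation and put $e=(1+c)t$. Since $1+c$ has rank one on each $H_f$, the number of forms in (1) also equals $\rho(e(M/IM))k+O(1)$. The coefficient is positive, so it is at least $1/12$ by Lemma \ref{lem:twelve}. The total number of forms of level one is $k/12+O(1)$.

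For (3), let $\xi$ be a character of $\Z_p^\times$ whose square has conductor $p^m$. Let $\sigma_\xi$ be the representation of $K$ induced from the character $\mat abcd\mapsto\xi^2(a)\xi^{-1}(ad-bc)$ of the subgroup $c\equiv0\bmod p^m$. It is irreducible, has dimension $p^m+p^{m-1}$, and is trivial on $J_m$. It is a type \cite{He}: an irreducible smooth representation of $G$ contains it exactly when it is a principal series $\pi(\tilde\xi,\tilde\xi^{-1})$ with $\tilde\xi$ extending $\xi$. In particular $\sigma_\xi$ determines $\xi^{\pm1}$. Such a principal series has root number $\xi(-1)$ and conductor divisible by $p^2$.

There are $\gg p^m$ characters $\xi$ of the parity that makes a weight two form in $\cS$ even. Let $\sigma\subset C(K/J_m)$ be the sum of the corresponding isotypic components. Then $\dim\sigma\gg p^{3m}$, so the right side of \eqref{eq:count} is positive for large $m$.
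\end{proof}

\begin{lemma}\label{lem:noether}
If $\cB\subset\cS$ is not sparse, there is a large prime $\fq$ such that $\cB$ meets $\cS(\fq,t)$ for every $t\notin\fq$.
\end{lemma}

\begin{proof}
Choose an ideal $\fq$ maximal among those for which $\cB\cap\cS(\fq,1)$ is not sparse. A finite union of sparse sets is sparse, so $\fq$ is prime. For $t\notin\fq$, the set $\cB\cap\cS(\fq+(t),1)$ is sparse by maximality. Hence $\cB\cap\cS(\fq,t)$ is not sparse. It is therefore nonempty, and $\rho(\fq,t)>0$ by Proposition \ref{prop:supply}.
\end{proof}

\section{Central values}

\subsection{The module of periods}

Fix a large prime $\fq$, and put $R=\T/\fq$ and $X=M/\fq M$. We use the same letter for an element of $\T$ and its image in the domain $R$.

\begin{definition}
The module of periods $\cP$ is the module of $\Gamma$-coinvariants of $X^{\tau=1}$. It carries commuting actions of $R$ and $\mathrm{Gal}(\overline\Q/\Q)$.
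\end{definition}

A smooth vector fixed by $\tau$ is fixed by the upper and lower unipotent subgroups, and hence by $J_2$. By Pontryagin duality,
\begin{equation}\label{eq:mautner}
Y/(\tau-1)Y\ \text{ is a quotient of }\ Y_{J_2}\qquad\text{for every $Y$ in $\mathfrak C$.}
\end{equation}

\begin{lemma}\label{lem:fg}
The $R$-module $\cP$ is finitely generated.
\end{lemma}

\begin{proof}
Let $\gamma$ generate an open subgroup $\Z_p$ of $\Gamma$. Write $C(Y)$ for the Koszul complex of the commuting operators $\tau-1$ and $\gamma-1$ on $Y$. If $Y$ is irreducible, then $Y/(\tau-1)Y$ is finite by \eqref{eq:mautner} and admissibility, and $Y^{\tau=1}$ is finitely generated over $\F[[\gamma-1]]$ by Theorem \ref{thm:colmez}. So $C(Y)$ has finite homology, and the same follows for every $Y$ of finite length.

Let $z_1,\dots,z_r$ generate the Jacobson radical of $Z$. Let $C_j$ be the tensor product of $C(X)$ with the Koszul complex on $z_1,\dots,z_j$. The Koszul homology of $z_1,\dots,z_r$ on $\fm(X)$ is finite, so their Koszul homology on $X$ has finite length. Therefore $C_r$ has finite homology.

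There is an injection $H_*(C_{j-1})/z_j\hookrightarrow H_*(C_j)$, and these are compact $Z$-modules. By the topological Nakayama lemma and descending induction on $j$, the homology of $C_0=C(X)$ is finitely generated over $Z$. Finally, $X^{\tau=1}/(\gamma-1)$ embeds in $H_1(C(X))$ and surjects onto $\cP$.
\end{proof}

\begin{lemma}\label{lem:four}
The generic rank of $\cP$ over $R$ is at most four.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:supply}, the ring $R$ has infinitely many $\Qpb$-points, so it is not finite over $\cO$. By \eqref{eq:mautner}, the module $X/(\tau-1)X$ is finite over $\cO$. Some nonzero $t\in R$ therefore kills it, and we may also arrange that $\fm(X)[1/t]$ is free.

For each ideal $I\subset R$, exactness gives $\fm(\Tor_1^R(X,R/I))=\Tor_1^R(\fm(X),R/I)$. A power of $t$ kills the right side, and so kills $\Tor_1^R(X,R/I)$. Thus $X[1/t]$ is flat, and the sequence
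\begin{equation}\label{eq:flat}
0\to X^{\tau=1}[1/t]\to X[1/t]\xrightarrow{\ \tau-1\ }X[1/t]\to0
\end{equation}
remains exact after any base change.

The number of forms of level $N$ and weight $k$ for which $a_p$ is a $p$-adic unit is bounded in $k$ \cite[\S7.2]{Hi}. By Proposition \ref{prop:supply}(1), we can choose $g\in\cS(\fq,t)$ of level $N$ and weight $k>2$ with $a_p(g)$ a non-unit. For a sufficiently large $L'$, let $\Pi_g$ be the $\lambda_g$-eigenspace in $\Pi\otimes L'$. Its dual is $X\otimes_{R,\lambda_g}L'$.

The irreducible representation $\pi_g\otimes W_k$ embeds in $\Pi_g$, and hence in an absolutely irreducible subquotient $B$. This $B$ is not ordinary. Indeed, characters and twists of the continuous Steinberg representation have no locally algebraic vectors of weight $k>2$, and an embedding into a unitary principal series would make $a_p(g)$ a unit. By Theorem \ref{thm:pt}, we have $\Pi_g\simeq B^{\oplus d}$. Since $\Hom_K(W_k,\Pi_g)$ has dimension two by \eqref{eq:classical}, we have $d\le2$.

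By \eqref{eq:flat}, the fiber $\cP\otimes_{R,\lambda_g}L'$ is the space of $\Gamma$-coinvariants of $(\Pi_g^*)^{\tau=1}$. It has dimension $2d\le4$ by Theorem \ref{thm:colmez}. The generic rank of a finitely generated module is at most the dimension of any fiber.
\end{proof}

\subsection{Specialization at newforms}

Let $\Xi$ be the set of primitive Dirichlet characters of order at most two that equal $1$ at every prime dividing $Np$. For $\chi\in\Xi$ of conductor $D$, define $\mu_\chi\in M$ by
\[\mu_\chi(\Phi)=\sum_{a\bmod D}\chi(a)\,\Phi(\{0,\infty\},n_a).\]
Here $n_a$ has component $\mat1{a/D}01$ away from $p$, and component $1$ at $p$. The rational matrix $\mat p001^{-1}$ fixes $\{0,\infty\}$ and carries $n_a\tau K^p$ to $n_{a'}K^p$, where $pa'\equiv a\bmod D$. Since $\chi(p)=1$, the functional $\mu_\chi$ is fixed by $\tau$. We also write $\mu_\chi$ for its image in $\cP$.

\begin{lemma}\label{lem:sp}
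For each $f\in\cS(\fq,1)$, there is a Galois-equivariant linear map
\[\mathrm{sp}_f:\cP\otimes_{R,\lambda_f}\Qpb\longrightarrow H_f^*\]
such that, for $\chi\in\Xi$, we have $\mathrm{sp}_f(\mu_\chi)\ne0$ if and only if $r(f\otimes\chi)=0$.
\end{lemma}

\begin{proof}
Let $f$ have weight $k$. Using the newvector of $\pi_f$, identify $H_f$ with the $f$-eigenspace of classical $W_k^*$-valued modular symbols at the level of $f$. It is spanned by the symbol
\[\phi_f(\{x,y\})(P)=\int_x^yf(z)P(z,1)\,dz\]
and its complex conjugate. Let $P_0(u,v)=(uv)^{k/2-1}$. Under \eqref{eq:classical}, a symbol $\phi\in H_f$ and the vector $P_0$ give an element $\Phi_\phi\in\Pi\otimes\Qpb$. It satisfies $\Phi_\phi(\delta,g)=\phi(\delta)(gP_0)$ for $\delta\in\Delta_0$ and upper triangular $g\in\GL_2(\Z_p)$.

Both the newvector and $P_0$ are fixed by $\Gamma$, so $\Phi_\phi$ is a $\Gamma$-invariant $\lambda_f$-eigenvector. The formula $\mathrm{sp}_f(\mu)(\phi)=\mu(\Phi_\phi)$ therefore defines an equivariant map. Translating by the rational matrix $\mat1{-a/D}01$ gives
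\[\mu_\chi(\Phi_{\phi_f})=\sum_{a\bmod D}\chi(a)\int_0^{i\infty}f(z-a/D)\,z^{k/2-1}dz.\]
This is a nonzero multiple of $L(f\otimes\chi,k/2)$. The conjugate symbol gives the conjugate number.
\end{proof}

\begin{prop}\label{prop:propagate}
Suppose that, for every $t\notin\fq$, the set $\cS(\fq,t)$ contains a form with $r(f)=0$. Then there is $t\notin\fq$ such that every even form in $\cS(\fq,t)$ has $r(f)=0$.
\end{prop}

\begin{proof}
Let $\cP'\subset\cP$ be the Galois-stable submodule generated by the $\mu_\chi$ with $\chi\in\Xi$ odd. Let $\cP''$ be the Galois-stable submodule generated by $\cP'$ and $\mu_1$. Choose $t\notin\fq$ such that $\cP'$, $\cP''/\cP'$ and $\cP/\cP''$ become free over $R[1/t]$.

By Proposition \ref{prop:supply}(1), there is an odd form $g\in\cS(\fq,t)$. By Theorem \ref{thm:bfh} and Lemma \ref{lem:sp}, the map $\mathrm{sp}_g$ is nonzero on $\cP'$. Since $H_g$ is irreducible, $\cP'$ has rank at least two.

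If $f$ is even, then $\mathrm{sp}_f$ kills $\cP'$ by the functional equation. By hypothesis there is an even $f\in\cS(\fq,t)$ with $\mathrm{sp}_f(\mu_1)\ne0$. So $\cP''/\cP'$ also has rank at least two. Lemma \ref{lem:four} now forces $\cP[1/t]=\cP''[1/t]$.

Let $f\in\cS(\fq,t)$ be any even form. Theorem \ref{thm:bfh} gives $\chi\in\Xi$ with $\mathrm{sp}_f(\mu_\chi)\ne0$, so $\mathrm{sp}_f$ is nonzero on $\cP''$. It kills $\cP'$, and hence $\mathrm{sp}_f(\mu_1)\ne0$.
\end{proof}

\subsection{Changing the prime}

\begin{theorem}\label{thm:even}
For every $N$, $p$ and choice of signs, the following hold.
\begin{enumerate}
\item For each large prime $\fq$, there is $t\notin\fq$ such that every even form in $\cS(\fq,t)$ has $r(f)=0$.
\item The even forms in $\cS$ with $r(f)>0$ form a sparse set.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) implies part (2) by Lemma \ref{lem:noether}. Let $A(Q)$ be the assertion that the number of even newforms of level $Q$ and weight $k$ with $r(f)>0$ is bounded in $k$. It involves no choice of prime. The theorem for $(N,p)$ implies $A(Np^n)$ for every $n\ge0$.

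Conversely, $A(N)$ implies the theorem for $(N,p)$, for every $p\nmid N$. Indeed, by Proposition \ref{prop:supply}(1), each $\cS(\fq,t)$ with $\fq$ large and $t\notin\fq$ contains $\gg k$ even forms of level $N$ and weight $k$, for large $k$ in one class modulo $4$. By $A(N)$ one of them has $r(f)=0$, and Proposition \ref{prop:propagate} applies.

By induction on the number of prime factors of the level, it remains to prove the theorem for $(N,p)=(1,2)$. The number of forms of level one and weight $k$ with $r(f)=0$ is unbounded in $k$ \cite{BF2}. By Proposition \ref{prop:supply}(2), each $\cS(\fq,t)$ as above contains one of them, and Proposition \ref{prop:propagate} applies again.
\end{proof}

\section{Heegner points}

\subsection{Logarithms in the tower}

Let $F$ be an imaginary quadratic field in which all primes dividing $2Np$ split, and let $\chi_F$ be its character. Let $\fp$ be the prime over $p$ determined by $F\subset\C\simeq\Qpb$, and choose an ideal $\fn$ with $\cO_F/\fn\simeq\Z/N$. For each elliptic curve $A$ with normalized complex multiplication by $\cO_F$, put $x_{A,n}=(A,A[\fn\fp^n])\in X_0(Np^n)$. Set
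\[y_n=\sum_A(x_{A,n}-\infty)\in J_0(Np^n)(F).\]
For a cusp form $f$ of weight two on $\Gamma_0(Np^n)$, with differential $\omega_f=f(q)\,dq/q$, define
\[\cL_F(f)=\log_{\omega_f}(y_n)\]
using the $p$-adic logarithm of the Jacobian. The forgetful map sends $y_{n+1}$ to $y_n$ and preserves $q$-expansions, so $\cL_F(f)$ does not depend on $n$. Since $F\subset\Q_p$, the functional $\cL_F$ is defined over $\Q_p$.

\begin{lemma}\label{lem:gz}
Let $f$ be a newform of weight two and level $Np^n$. Then $\cL_F(f)\neq0$ if and only if $r(f)+r(f\otimes\chi_F)=1$.
\end{lemma}

\begin{proof}
By Gross--Zagier \cite{GZ}, the second condition holds exactly when the $f$-component of $y_n$ in $J_0(Np^n)(F)\otimes\C$ is nonzero. If this component is zero, then $\cL_F(f)=0$ by Hecke equivariance.

Suppose it is nonzero. The image $y$ of $y_n$ in the $\Q$-simple quotient $A_f$ then has infinite order, so $\log y\ne0$. Modulo torsion, complex conjugation acts on $y_n$ as the Fricke involution, and hence on $y$ by a sign. The identity component of the Zariski closure of $\Z y$ is therefore defined over $\Q$, and so equals $A_f$.

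We now use the $p$-adic analytic subgroup theorem \cite{FP}. It says that if an algebraic point has nonzero logarithm lying in a $\overline\Q$-rational subspace $V$ of the Lie algebra, then the point lies in an algebraic subgroup whose Lie algebra is contained in $V$. Taking $V=\ker\omega_f$, we conclude that $\log_{\omega_f}y\ne0$.
\end{proof}

\begin{lemma}\label{lem:bounded}
There is a constant $C$, independent of $n\geq1$, such that $|\cL_F(f)|\le C\sup_j|a_j(f)|$ for every $f\in S_2(\Gamma_0(Np^n),\Q_p)$ with $U_pf=0$.
\end{lemma}

\begin{proof}
Assume $|a_j(f)|\le1$ for all $j$. Let $X^{\rm ord}$ be the complement of the supersingular residue discs in $X_0(N)$, taken with its smooth model over $\Z_p$. The connected part of the $p^n$-torsion defines a rigid analytic section $s_n:X^{\rm ord}\to X_0(Np^n)$ that preserves the parameter $q$ \cite{Ka}. The reduction of $X^{\rm ord}$ is smooth and irreducible, so the integrality of the $q$-expansion implies that $s_n^*\omega_f$ is an integral differential.

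We have $x_{A,n}=s_n(x_{A,0})$, and $x_{A,0}$ is defined over $\Q_p^{\rm ur}$. The correspondence $U_p$ sends $x_{A,n}$ to $\sum_Bs_n(z_B)$, where $B$ runs over the $p$ subgroups of order $p$ other than $A[\fp]$, and $z_B$ is the quotient of $x_{A,0}$ by $B$. Each $B$ reduces to the unique \'etale subgroup of order $p$. So all the $z_B$ lie in the residue disc of $x_{A',0}$, where $A'=A/A[\bar\fp]$.

Choose a parameter $T$ on this disc, defined over $\Q_p^{\rm ur}$ and vanishing at $x_{A',0}$. Each $z_B$ has degree at most $p$ over $\Q_p^{\rm ur}$, so $|T(z_B)|\le p^{-1/p}$. On a disc, the abelian logarithm is computed by termwise integration \cite[\S3]{KRZ}. Hence
\[\big|\log_{\omega_f}(s_n(z_B)-x_{A',n})\big|\le C_0:=\max_{j\ge1}j\,p^{-j/p}.\]
Since $U_pf=0$ and $U_p(\infty)=p\cdot\infty$, we have
\[0=\log_{\omega_f}U_p(x_{A,n}-\infty)=p\log_{\omega_f}(x_{A',n}-\infty)+\sum_B\log_{\omega_f}(s_n(z_B)-x_{A',n}).\]
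The map $A\mapsto A'$ is a permutation, so the lemma holds with $C=pC_0$.
\end{proof}

Let $\cS_2\subset\cS$ be the set of forms of weight two whose level is divisible by $p^2$. These satisfy $U_pf=0$.

\begin{prop}\label{prop:element}
There are an element $t_F\in\T$ and an integer $c$ such that $\lambda_f(t_F)=p^c\cL_F(f)$ for all $f\in\cS_2$.
\end{prop}

\begin{proof}
Choose $c$ with $p^c\ge C$. In the kernel of $U_p$ on $S_2(\Gamma_0(Np^n),\Q_p)$, consider the lattice of forms with integral $q$-expansion. Its dual lattice is spanned by the functionals $a_j$ with $p\nmid j$. By Lemma \ref{lem:bounded}, on this kernel $p^c\cL_F$ is a finite $\Z_p$-linear combination of these $a_j$.

For $\ell\mid N$, the coefficient $a_\ell(f)$ is constant on $\cS_2$: it is $-\eta_\ell$ if $\ell^2\nmid N$, and $0$ otherwise. For $p\nmid j$, it follows that $a_j(f)$ is a fixed integral polynomial in the $\lambda_f(T_\ell)$. So the set of $t\in\T$ satisfying the required identity for all $f\in\cS_2$ of level dividing $Np^n$ is nonempty. These sets are cosets of ideals, hence closed, and they decrease with $n$. Since $\T$ is compact, they have a common element.
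\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
The number of newforms of weight two and level $Np^n$ with $r(f)\ge2$ is $O_{N,p}(p^{n/2})$.
\end{theorem}

\begin{proof}
We must show that $\cB=\{f\in\cS_2:r(f)\ge2\}$ is sparse. Suppose not, and let $\fq$ be the large prime given by Lemma \ref{lem:noether}. Take $t$ as in Theorem \ref{thm:even}(1). By Proposition \ref{prop:supply}(3), there is an even form $f_0\in\cS_2\cap\cS(\fq,t)$, and it has $r(f_0)=0$.

By Theorem \ref{thm:bfh}, there is an imaginary quadratic field $F$, split at the primes dividing $2Np$, with $r(f_0\otimes\chi_F)=1$. Lemma \ref{lem:gz} and Proposition \ref{prop:element} give $\lambda_{f_0}(t_F)\ne0$. Hence $t_F\notin\fq$.

By the choice of $\fq$, some $f\in\cB$ lies in $\cS(\fq,t_F)$. Then $\cL_F(f)\ne0$, so $r(f)\le1$ by Lemma \ref{lem:gz}. This is a contradiction.
\end{proof}

\section{Application: the rank of $J_0(Np^n)$}

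To pass from a statement about almost all forms to one about the Jacobian, we need to control the signs and to bound the contribution of the exceptional forms. Constants in this section depend on $N$ and $p$.

\begin{theorem}\label{thm:rank}
Let $Q=Np^n$ with $n\geq1$, and let $g=\dim J_0(Q)$. Then
\[\rank J_0(Q)(\Q)=\tfrac12g+O(p^{n/2}),\qquad\ord_{s=1}L(J_0(Q),s)=\tfrac12g+O(np^{n/2}).\]
\end{theorem}

\begin{proof}
For a newform $f$ of weight two, put $r_{\rm MW}(f)=\rank A_f(\Q)/\dim A_f$. The dimension, rank and analytic rank of $J_0(Q)$ are the sums of $1$, $r_{\rm MW}(f)$ and $r(f)$ over the newforms of levels $Q'=N'p^j$ dividing $Q$. Each form is counted with multiplicity equal to the number of divisors of $Q/Q'$, which is $O(n-j+1)$. Since $\sum_{j\le n}(n-j+1)p^{j/2}=O(p^{n/2})$, it suffices to prove the corresponding estimates for the newforms of each level $Q'$.

\emph{Signs.} For $Q'>4$, the Fricke involution of $X_0(Q')$ has at most $2h(-4Q')$ fixed points. The orders of discriminant $-4Q'$ lie in finitely many quadratic fields, so the class number formula for orders gives $h(-4Q')=O(p^{j/2})$. By the Lefschetz formula, the trace of the involution on $S_2(\Gamma_0(Q'))$ is $O(p^{j/2})$. This trace is the sum of the traces on the new subspaces of levels $Q'/d^2$. By M\"obius inversion, the number of odd newforms of level $Q'$ differs from half of the total by $O(p^{j/2})$.

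\emph{Typical forms.} If $r(f)\le1$, then $r_{\rm MW}(f)=r(f)$ by Gross--Zagier and Kolyvagin--Logach\"ev \cite{GZ,KL}. This number is $0$ for even $f$ and $1$ for odd $f$.

\emph{Exceptional forms.} By Theorem \ref{thm:main}, only $O(p^{j/2})$ forms remain. Each has $r(f)=O(1+\log Q')=O(n)$ by Jensen's formula. It is left to show that $r_{\rm MW}(f)=O(1)$.

Let $G_S$ be the Galois group of the maximal extension of $\Q$ unramified outside $Np\infty$. Let $V_f$ be the $f$-part of the $p$-adic Tate module of $A_f$ over $\Qpb$, and let $\bar V_f$ be its semisimplified reduction. The Kummer map and reduction of a lattice give
\[r_{\rm MW}(f)\le\dim H^1(G_S,V_f)\le\dim H^1(G_S,\bar V_f)<\infty.\]
The rings $\T$ for the tame levels $N'\mid N$ are semilocal with finite residue fields. So only finitely many $\bar V_f$ occur, and the right side is bounded.
\end{proof}

\end{document}
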